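\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,mathrsfs,times}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\Et}{\tilde{\mathbf{E}}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\dee}{\mathrm{d}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\norm}[1]{\|#1\|}
\newcommand{\avg}[1]{\langle #1\rangle_\eps}
\DeclareMathOperator{\tr}{tr}

\newtheorem{theoremAlpha}{Theorem}
\renewcommand{\thetheoremAlpha}{\Alph{theoremAlpha}}
\newtheorem{corollaryAlpha}[theoremAlpha]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{assumption}{Assumption}
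\numberwithin{equation}{section}

\begin{document}

\title{A dimension-free method for lower bounds on Lyapunov exponents,\\ and extensive chaos in anharmonic lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We develop a method for bounding from below the sum of the positive Lyapunov exponents of a weakly damped, weakly driven Hamiltonian lattice, with constants that do not depend on the number of particles. It rests on (i) a dimension-free inequality for the growth of Lagrangian volumes under small random symplectic shears, and (ii) an adaptive conditioning which extracts such shears from additive noise. The outcome is a finite-time criterion. If local Poisson brackets of the Hamiltonian flow reach a large size $B$ with a fixed probability, then the Langevin dynamics with small friction $\gamma$ has positive exponents summing to at least $cB^2\gamma$ per particle. We deduce that every finite lattice of harmonically coupled polynomial anharmonic oscillators is chaotic at small friction, at any coupling and temperature. At high temperature the chaos is extensive, however small the friction: the sum and the number of the positive exponents are proportional to the number of particles. This includes the lattice $\phi^4$ model in every dimension.
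\end{abstract}

\setcounter{tocdepth}{1}
{\small\tableofcontents}

\section{Introduction}

Large nonlinear systems are expected to be chaotic in a strong sense: the number of positive Lyapunov exponents, and their sum, should grow in proportion to the size of the system. This is known as \emph{extensive chaos}. It has been seen in simulations of anharmonic lattices for forty years, but to our knowledge it has not been proved for any of the standard lattices, even in contact with a weak heat bath. A bath supplies randomness, which helps, but it also supplies friction. Volumes then contract, and qualitative criteria no longer decide the sign of any exponent. Bedrossian, Blumenthal and Punshon-Smith \cite{BBPS} overcame friction in each fixed dimension for a class of bilinear equations. Their argument proceeds by compactness and concerns only the top exponent.

This paper gives a method whose constants are independent of the dimension and which bounds the sum of the positive exponents. It has two ingredients:
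\begin{itemize}
\item[(i)] an inequality (Theorem \ref{thm:A}) showing that each small random symplectic shear adds a fixed multiple of its squared size to the logarithmic growth of Lagrangian volumes, however the shears are positioned relative to one another; and
\item[(ii)] a conditioning procedure which finds such shears inside the linearization of an SDE with additive noise, and which turns (i) into a lower bound in terms of the finite-time behavior of the noiseless flow (Theorem \ref{thm:B}).
\end{itemize}
We apply the method to anharmonic lattices with a Langevin thermostat. All of them are chaotic at small friction, and they are extensively chaotic at weak coupling or high temperature (Theorem \ref{thm:C} and Corollary \ref{cor:D}).

\subsection{Overview of results}

Let $\mathcal G$ be a graph with vertices $1,\dots,n$ and degrees at most $\Delta$, for example a box in a cubic lattice of any dimension. Fix an integer $d\ge2$. Let $\mathcal P$ be the set of pairs $(V,\kappa)$, where $V$ is a polynomial of degree $2d$ with positive leading coefficient and $\kappa\ge0$. Put
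\[
H(q,p)=\tfrac12|p|^2+U(q),\qquad U(q)=\sum_{j=1}^nV(q_j)+\frac\kappa2\sum_{\{i,j\}\text{ edge}}(q_i-q_j)^2 .
\]
The Langevin dynamics with friction $\gamma>0$ and temperature $T>0$ is
\begin{equation}\label{eq:SDE}
\dee q=p\,\dee t,\qquad \dee p=-\nabla U(q)\,\dee t-\gamma p\,\dee t+\sqrt{2\gamma T}\,\dee W ,
\end{equation}
where $W$ is a standard Wiener process in $\R^n$. Its unique stationary law is the Gibbs measure $\mu\propto e^{-H/T}\dee q\,\dee p$ (see e.g. \cite{MSH}). The derivative of the stochastic flow has deterministic Lyapunov exponents $\lambda_1\ge\dots\ge\lambda_{2n}$, and these satisfy
\begin{equation}\label{eq:pair}
\lambda_i+\lambda_{2n+1-i}=-\gamma
\end{equation}
(see \cite{Dre} and Section \ref{sec:lin}). For a harmonic lattice they are all negative. We bound $\lambda_1+\dots+\lambda_n$ from below, and hence also the sum of the positive exponents. Dividing $q$ and $p$ by $\sqrt T$ replaces $V$ by $T^{-1}V(\sqrt T\,\cdot)$ and $T$ by $1$, so we take $T=1$ unless $T$ is mentioned.

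\subsubsection*{Volume growth under random shears}

Let $J=\left(\begin{smallmatrix}0&\Id\\-\Id&0\end{smallmatrix}\right)$ act on $\R^{2n}$. For a matrix $g$ and a subspace $E$, let $\cV(g,E)$ be the logarithm of the factor by which $g$ expands volume on $E$. We write $\norm\cdot_1$ and $\norm\cdot_2$ for the trace and Hilbert--Schmidt norms.

Suppose that $s$ is symmetric and $sJ=-Js$, and put $k=J|s|$, where $|s|=(s^2)^{1/2}$. Then $(k+s)^2=0$, and $\Id\pm(k+s)$ are symplectic shears with hyperbolic part $\pm s$ and rotational part $\pm k$. To second order in $s$, the matrices $e^{\pm k}e^{\pm s}$ agree with $(\Id\pm(k+s))e^{ks}$. They therefore represent these shears after a change of inner product that does not depend on the sign. Our first result concerns products of matrices of approximately this form.

\begin{theoremAlpha}\label{thm:A}
There are absolute constants $\delta,c>0$ with the following property. Let $s_1,\dots,s_N$ be deterministic symmetric $2n\times2n$ matrices anticommuting with $J$, with $\eta_i:=\norm{s_i}_2\le\delta$, and put $k_i=J|s_i|$. Let $\eps_1,\dots,\eps_N$ be independent fair signs, and let $g_i$ be a symplectic matrix depending on $\eps_i,\dots,\eps_N$. Suppose that the values $g_i^\pm$ of $g_i$ at $\eps_i=\pm1$ always satisfy
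\begin{equation}\label{eq:shear}
\big\|\tfrac12(g_i^+-g_i^-)-k_i-s_i\big\|_2\le\delta\eta_i,\qquad
\big\|\tfrac12(g_i^++g_i^-)-\Id-k_is_i\big\|_1\le\delta\eta_i^2 .
\end{equation}
Then for every deterministic Lagrangian subspace $E$,
\[
\E\,\cV(g_1\cdots g_N,E)\ge c\sum_{i=1}^N\eta_i^2-n .
\]
\end{theoremAlpha}

No irreducibility or bracket condition is assumed. The dimension appears only in the last term, which is irrelevant for long products.

\subsubsection*{Poisson brackets and Lyapunov exponents}

For the \emph{Hamiltonian} flow, that is, for $\gamma=0$, let
\[
\chi_j(t)=\frac{\partial q_j(t)}{\partial p_j(0)}=\{q_j(t),q_j(0)\}
\]
be the response of particle $j$ to a kick that it received at time $0$. We regard it as a random variable under $\mu$.

\begin{theoremAlpha}\label{thm:B}
Fix $\Delta$, a compact set $\mathcal K\subset\mathcal P$ and $\zeta\in(0,1)$. There are $c,B_0>0$ such that for all $B\ge B_0$ and $t_0\ge1$ there is $\gamma_0>0$ with the following property. If $(V,\kappa)\in\mathcal K$, the graph $\mathcal G$ has degrees at most $\Delta$, and
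\begin{equation}\label{eq:hyp}
\frac1n\sum_{j=1}^n\int_{t_0}^{t_0+1}\mu\big(|\chi_j(t)|\ge B\big)\,\dee t\ge\zeta ,
\end{equation}
then $\lambda_1+\dots+\lambda_n\ge cB^2\gamma\,n$ for all $\gamma\in(0,\gamma_0]$.
\end{theoremAlpha}

None of $c$, $B_0$, $\gamma_0$ depends on $n$. Condition \eqref{eq:hyp} involves a bounded time interval and does not ask for exponential growth. In particular, nothing needs to be known about the Hamiltonian motion on the time scale $1/\gamma$.

\subsubsection*{Application to anharmonic lattices}

The period of an anharmonic oscillator depends on its energy, and this shear makes $\chi_j(t)$ grow linearly. Combined with Theorem \ref{thm:B}, it gives the following.

\begin{theoremAlpha}\label{thm:C}
\hspace{1em}
\begin{itemize}
\item[(i)] For every finite graph, every $(V,\kappa)\in\mathcal P$ and every $T>0$,
\[
\lim_{\gamma\to0}\frac{\lambda_1+\dots+\lambda_n}{\gamma}=\infty .
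\]
\item[(ii)] Fix $\Delta$, $K\ge1$ and $(V_0,0)\in\mathcal P$. There are $\gamma_0>0$ and a neighborhood $\mathcal U\subset\mathcal P$ of $(V_0,0)$ such that
\[
\lambda_1+\dots+\lambda_n\ge K\gamma\,n
\]
for all $(V,\kappa)\in\mathcal U$, all $\gamma\in(0,\gamma_0]$ and all graphs with degrees at most $\Delta$.
\end{itemize}
\end{theoremAlpha}

In (ii) the coupling may be held fixed while $\gamma\to0$ and $n\to\infty$, in either order. It is then arbitrarily large compared with the noise and with the lower bound itself, so the result is not a perturbation of the corresponding statement for uncoupled oscillators.

After rescaling, high temperature is weak coupling. Recall that the \emph{Lyapunov dimension} is the largest $x\in[0,2n]$ at which the piecewise linear interpolation of $r\mapsto\lambda_1+\dots+\lambda_r$ is nonnegative.

\begin{corollaryAlpha}[Extensive chaos]\label{cor:D}
Fix $\Delta$, $K\ge1$ and any $(V,\kappa)\in\mathcal P$. There is $T_0$ such that for all $T\ge T_0$, all $\gamma\in(0,1]$ and all graphs with degrees at most $\Delta$:
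\begin{itemize}
\item[(a)] the sum of the positive Lyapunov exponents is at least $K\gamma n$;
\item[(b)] the Lyapunov dimension is at least $(2-K^{-1})n$;
\item[(c)] at least $cn$ exponents are positive, where $c>0$ depends only on $V,\kappa,\Delta,T,\gamma$.
\end{itemize}
\end{corollaryAlpha}

The case $V(q)=q^4+aq^2$, with $a$ of either sign, is the lattice $\phi^4$ model.

\subsection{Context within prior work}

The large volume limit of the Lyapunov spectrum was discussed by Ruelle \cite{Rue} and Sinai \cite{Sin}. For oscillator chains it was computed numerically by Livi, Politi and Ruffo \cite{LPR}. Eckmann and Wayne \cite{EW}, building on Newman \cite{New}, studied it by replacing the linearized flow with independent random matrices. The rigorous examples of extensive chaos known to us are built from hyperbolic parts, as with hard spheres \cite{SC} and weakly coupled expanding maps \cite{BS}. Without such structure the deterministic problem is hard even in the lowest dimension. Positive entropy for the standard map has only just been announced \cite{OAI,Sli}, and coupled standard maps with strong expansion and noise were treated in \cite{BXY}. For random flows on compact manifolds the sum of the positive exponents equals the entropy \cite{LY}, which explains its interest. We do not use this fact.

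For Langevin dynamics, the sign of $\lambda_1$ decides whether nearby trajectories driven by the same noise synchronize. This question arises in molecular simulation \cite{FH,UAV}. For one degree of freedom, Baxendale and Goukasian \cite{BG} showed that shear and noise of variance $\gamma$ produce an exponent of order $\gamma^{1/3}$. The work closest to ours is \cite{BBPS}, where $\lambda_1/\gamma\to\infty$ is proved for bilinear systems such as Lorenz 96. The proof there uses a Fisher information form of Furstenberg's entropy \cite{Fur} and a H\"ormander condition on the projective bundle. See \cite{BPS} for the Galerkin--Navier--Stokes equations. We take from \cite{BBPS} the strategy of showing that exponents of order $\gamma$ force the noiseless flow to be nearly isometric, and then excluding this by shear. That paper also suggests using shear between invariant tori, and it names weakly dissipative many-particle systems as a case which its verification of the bracket condition is unlikely to reach. Our proof uses neither the Fisher information identity nor hypoelliptic regularity estimates.

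Theorem \ref{thm:A} belongs to the quantitative theory of random matrix products. Bednarski, DeWitt and Quas \cite{BDQ} treat non-stationary products with nondegenerate noise. Drogin \cite{Dro} obtains sharp gaps for transfer matrices with full GOE blocks. With only on-site noise, Schulz-Baldes \cite{SB} gives weak disorder expansions at fixed width $n$, and Binder, Goldstein and Voda \cite{BGV} bound the sum of the nonnegative exponents from below by a multiple of $n^{-a}$ for any $a>0$. We need a bound that is linear in $n$, with on-site noise and an arbitrary time-dependent background.

Several of our tools have familiar ancestors. Lemma \ref{lem:gain} is a standard second order computation, and our inner products, built backward in time, play the role of the Weyl functions in \cite{KS}. Hiding one binary digit of a random variable is a Bernoulli decomposition in the sense of \cite{AGKW}. The locality estimates are in the spirit of \cite{MPPT}. We believe that the test function of Section \ref{sec:test} and the adaptive procedure of Section \ref{sec:extract} are new.

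\subsection{Conclusion and outlook for future work}

\noindent{\bf Lower temperatures.} Theorem \ref{thm:B} holds at every temperature and coupling. We verify \eqref{eq:hyp} uniformly in the graph only at weak coupling or high temperature. In the remaining cases extensive chaos is reduced to \eqref{eq:hyp}, but it is not proved.

\medskip\noindent{\bf Sharper rates.} One expects the sum of the positive exponents per particle to stay bounded away from zero as $\gamma\to0$. Our bounds vanish with $\gamma$, and they say nothing about the exponents of the Hamiltonian flow itself.

\medskip\noindent{\bf Other models.} We use that the linearized flow is conformally symplectic, and that moving one particle changes $\nabla^2U$ by a semidefinite matrix. Nonlinear couplings have the second property only on part of phase space. Lorenz 96 has no evident analogue of the first.

\subsection{Plan for the rest of the paper}

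Section \ref{sec:prelim} collects preliminaries, and Section \ref{sec:A} proves Theorem \ref{thm:A}. Section \ref{sec:extract} describes the conditioning procedure for a linear equation with independent random coefficients. Section \ref{sec:B} applies it to \eqref{eq:SDE} and proves Theorem \ref{thm:B}. Theorem \ref{thm:C} and Corollary \ref{cor:D} are proved in Section \ref{sec:shear}.

\section{Preliminaries}\label{sec:prelim}

We write $\norm\cdot$ for the operator norm, $\norm\cdot_p$ for the Schatten norms, and $\langle X,Y\rangle=\tr X^{\top}Y$. The symbol $O_p(x)$ denotes a matrix whose $p$-norm is at most $Cx$. We use freely H\"older's inequality for Schatten norms, and the fact that $0\le X\le Y$ implies $\norm X_2\le\norm Y_2$. We also need the Powers--St\o rmer inequality \cite{PS},
\begin{equation}\label{eq:PS}
\norm{X-Y}_2^2\le\norm{X^2-Y^2}_1\qquad\text{for }X,Y\ge0 .
\end{equation}
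Note that $\cV(gg',E)=\cV(g,g'E)+\cV(g',E)$, and that $\cV(g,E)\le\log\norm{\wedge^ng}$ if $\dim E=n$.

\subsection{The linearized equation}\label{sec:lin}

By a \emph{potential} we mean a continuous path $Q(t)$ of symmetric $n\times n$ matrices. Let $A_Q(t',t)$ be the propagator from time $t$ to time $t'$ of
\[
\dot z=\begin{pmatrix}0&\Id\\-Q(t)&0\end{pmatrix}z .
\]
It is symplectic. Let $e_j$ be the coordinate vectors of $\R^n$, and put $b_j=(0,e_j)\in\R^{2n}$. Adding $w(t)e_je_j^\top$ to $Q$ adds $w(t)\,b_jb_j^\top J$ to the generator. The response of position $i$ to momentum $j$ is
\[
\Gamma^Q_{ij}(t',t)=-b_i^\top JA_Q(t',t)b_j .
\]

Let $(q,p)$ be the stationary solution of \eqref{eq:SDE}. If $(\delta q,\delta p)$ solves the linearized equation, then $z=e^{\gamma t/2}(\delta q,\delta p+\frac\gamma2\delta q)$ solves the equation above with
\begin{equation}\label{eq:Q}
Q(t)=\nabla^2U(q(t))-\tfrac14\gamma^2\,\Id .
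\end{equation}
The exponents of $A_Q$ are therefore $\lambda_i+\gamma/2$. This gives \eqref{eq:pair} and
\begin{equation}\label{eq:L}
L:=\lim_{t\to\infty}\frac1t\,\E\log\norm{\wedge^nA_Q(t,0)}=\lambda_1+\dots+\lambda_n+\frac{\gamma n}2\ \ge0 .
\end{equation}
For $\gamma=0$ we have $\Gamma^Q_{jj}(t,0)=\chi_j(t)$.

\subsection{Estimates that are uniform in the graph}

Here $(V,\kappa)$ ranges over a compact set $\mathcal K$, and $\gamma\le1$. Constants may depend on $\mathcal K$ and $\Delta$, but not otherwise on the graph. The next three lemmas are proved in Appendix \ref{app}.

\begin{lemma}\label{lem:gibbs}
Under $\mu$, the density of $q_j$ is bounded by $C$, and $\E\exp(aq_j^{2d-2})\le C_a$ for every $a>0$.
\end{lemma}

Divide $A_Q$ into $2\times2$ blocks indexed by pairs of vertices. For an interval $I$, let $\mm_{ij}(Q;I)$ be the supremum of the norm of the $(i,j)$ block of $A_{Q+D}(t',t)$, over all $t,t'\in I$ and all diagonal potentials $D$ with $\norm{D}\le1$. Since $A(t,t')=J^\top A(t',t)^\top J$, the matrix $\mm$ is symmetric.

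\begin{lemma}[Locality]\label{lem:loc}
Let $Q$ be a random potential with the same off-diagonal entries as $\nabla^2U$. Suppose that $\sup_{j,t}\E\exp(a|Q_{jj}(t)|)\le C_a$ for all $a>0$. Let $\mm=\mm(Q;I)$ with $|I|\le S$. Then for all integers $r\ge1$,
\[
\sum_i\norm{\mm_{ij}}_{L^r}\le C,\qquad \E\tr\mm^r\le Cn ,
\]
where $C$ depends on $r$, $S$ and the $C_a$. Moreover, for $t,t'\in I$, the $(j,j)$ block of $A_Q(t',t)$ is within $C\kappa$, in $L^1$, of the propagator of the scalar potential $Q_{jj}$.
\end{lemma}

By Lemma \ref{lem:gibbs} and stationarity, this applies to \eqref{eq:Q}, including the case $\gamma=0$.

\begin{lemma}\label{lem:small}
Start \eqref{eq:SDE} and the Hamiltonian flow from the same point, with law $\mu$, and let $Q$ be given by \eqref{eq:Q}. Then $\E|\Gamma^Q_{jj}(t,0)-\chi_j(t)|\le C_S\sqrt\gamma$ for $0\le t\le S$.
\end{lemma}

\section{Volume growth under random shears}\label{sec:A}

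In this section we prove Theorem \ref{thm:A}. All constants are absolute. For a subspace $E$ with orthogonal projection $\Pi$, let $R_E=2\Pi-\Id$ be the reflection in $E$. If $E$ is Lagrangian, then $R_E$ anticommutes with $J$.

Here is the idea. One step increases the expected log-volume by about $\frac18\norm{[s,R_E]}_2^2$. This gain can vanish. When it does, however, the random rotation $e^{\pm k}$ moves $E$ at full speed, so $E$ cannot remain aligned with the deterministic matrices $s_i$ that are still to come. We measure the misalignment by the commutator of $R_E$ with an auxiliary matrix $\Xi$, which is a damped random sum of those $s_i$.

\subsection{Second order expansions}

Let $\Xi$ be a random symmetric matrix on an auxiliary probability space, with expectation $\Et$, and suppose that $\Et\,\Xi^2\le\frac16\Id$. Define the symmetric bilinear forms
\[
\beta(X,Y)=\Et\tr(\Xi X\Xi Y),\qquad \Psi(X,Y)=\Et\langle[\Xi,X],[\Xi,Y]\rangle ,
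\]
and write $\Psi(X)=\Psi(X,X)$. The Cauchy--Schwarz inequality gives $\norm{\Et\,\Xi Y\Xi}\le\norm Y$, and also $\Et\norm{\Xi X}_2^2\le\norm X_2^2$. Since $\Psi(X,Y)=\beta(\Id,YX^\top+X^\top Y)-2\beta(X^\top,Y)$, it follows that
\begin{equation}\label{eq:forms}
|\beta(X,Y)|+|\Psi(X,Y)|\le C\min\big(\norm X_1\norm Y,\ \norm X_2\norm Y_2\big).
\end{equation}

For a matrix $g$ depending on a sign $\eps$, write $g=g^{\rm ev}+\eps g^{\rm od}$. We denote the average over $\eps$ by $\avg\cdot$.

\begin{lemma}\label{lem:compare}
Let $E$ be any subspace of a Euclidean space, and let $F(g)$ be either $\cV(g,E)$ or $\Psi(R_{gE})$. Suppose that $\norm{g-\Id}_2$ and $\norm{\hat g-\Id}_2$ are at most $10\eta$ for both signs, with $\eta$ small enough. Then
\[
|\avg{F(g)}-\avg{F(\hat g)}|\le C\big(\eta\norm{(g-\hat g)^{\rm od}}_2+\norm{(g-\hat g)^{\rm ev}}_1+\eta^3\big).
\]
\end{lemma}

\begin{proof}
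With $X=\Pi(g^\top g-\Id)\Pi$, we have
\begin{equation}\label{eq:explicit}
\cV(g,E)=\tfrac12\tr\log(\Id+X),\qquad R_{gE}=2g\Pi(\Id+X)^{-1}\Pi g^\top-\Id .
\end{equation}
Expand both expressions in $Z=g-\Id$. The terms of degree three or more have total trace norm at most $C\norm Z_2^3$. Using \eqref{eq:forms} in the second case, we obtain
\[
F(\Id+Z)=F(\Id)+F_1(Z)+F_2(Z,Z)+O(\norm Z_2^3).
\]
Here $F_1$ is linear with $|F_1(Z)|\le C\norm Z_1$, and $F_2$ is bilinear with $|F_2(Z,Z')|\le C\norm Z_2\norm{Z'}_2$. The odd parts drop out of $\avg{F_1}$, and the claim follows.
\end{proof}

For the next two lemmas, fix $s$ as in Theorem \ref{thm:A} and a matrix $g=g^\pm$ satisfying \eqref{eq:shear}. Fix also a Lagrangian subspace $E$, and put
\[
\eta=\norm s_2\le\delta,\quad h=|s|,\quad k=Jh,\quad R=R_E,\quad r=\norm{[s,R]}_2\le2\eta .
\]
The matrix $h$ commutes with $J$, so $k$ is antisymmetric and $k^2=-s^2$. Hence
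\[
e^{\eps k}e^{\eps s}=\Id+\eps(k+s)+ks+O_1(\eta^3).
\]
By Lemma \ref{lem:compare}, replacing $g$ with $e^{\eps k}e^{\eps s}$ changes either average $\avg F$ by at most $C\delta\eta^2$.

\begin{lemma}\label{lem:gain}
We have $\avg{\cV(g,E)}\ge\frac18r^2-C\delta\eta^2$.
\end{lemma}

\begin{proof}
Since $e^{\eps k}$ is orthogonal, it suffices to consider $e^{\eps s}$. By \eqref{eq:explicit},
\[
\avg{\cV(e^{\eps s},E)}=\tr\Pi s^2\Pi-\tr(\Pi s\Pi)^2+O(\eta^3)=\norm{(\Id-\Pi)s\Pi}_2^2+O(\eta^3),
\]
and $\norm{(\Id-\Pi)s\Pi}_2^2=r^2/8$.
\end{proof}

\subsection{The test function}\label{sec:test}

Assume now that $\Xi$ also anticommutes with $J$. Let $\tilde\eps$ be a new independent fair sign on the auxiliary space, and set
\begin{equation}\label{eq:Xi}
\Xi_+=D\,\Xi\,D+\tilde\eps\,s,\qquad D=(\Id-6h^2)^{1/2}.
\end{equation}
Then $\Xi_+$ is symmetric and anticommutes with $J$. Moreover,
\[
\Et\,\Xi_+^2=D\,\Et[\Xi D^2\Xi]\,D+h^2\le\tfrac16D^2+h^2=\tfrac16\Id ,
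\]
so the recursion preserves our assumptions. Define
\[
\Theta(R)=\Et\norm{[\Xi,R]}_2^2-\tfrac16\Et\norm\Xi_2^2 ,
\]
and let $\Theta_+$ be the same expression with $\Xi_+$ in place of $\Xi$.

\begin{lemma}\label{lem:test}
We have $\avg{\Theta(R_{gE})}-\Theta_+(R)\ge\frac16\eta^2-Cr\eta-C\delta\eta^2$.
\end{lemma}

\begin{proof}
Let $s'=\frac12(s+RsR)$ and $h'=\frac12(h+RhR)$ be the parts of $s$ and $h$ that commute with $R$. Computing in an eigenbasis of $s$ gives $\norm{[h,R]}_2\le\norm{[s,R]}_2$. Therefore
\[
\norm{s-s'}_2\le r/2,\qquad\norm{h-h'}_2\le r/2 .
\]
Note that $h'\ge0$ commutes with $J$. Thus $k'=Jh'$ is antisymmetric and anticommutes with $R$. Put
\[
Z=[\Xi,R],\qquad x^2=\Et\norm{h'\Xi}_2^2,\qquad y^2=\Et\norm{h'Z}_2^2 .
\]
The matrix $Z$ is antisymmetric, so $\norm{Zh'}_2=\norm{h'Z}_2$.

\emph{Step 1: the motion of $E$.} Since $e^{-\eps s'}E=E$, we have $e^{\eps k}e^{\eps s}E=e^{\eps k}e^{\eps s}e^{-\eps s'}E$. The difference $e^{\eps k}e^{\eps s}e^{-\eps s'}-e^{\eps k'}$ has odd part $O_2(r+\eta^3)$ and even part $O_1(r\eta+\eta^3)$. By Lemma \ref{lem:compare}, we may therefore replace $g$ with $e^{\eps k'}$ at a cost of $C(r\eta+\delta\eta^2)$. The reflection in $e^{\eps k'}E$ is $e^{2\eps k'}R$, and by \eqref{eq:forms},
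\[
\avg{\Psi(e^{2\eps k'}R)}=\Psi(R)+4\Psi(k'R)-4\Psi(R,h'^2R)+O(\eta^3).
\]
Because $\Xi$ anticommutes with $J$,
\[
[\Xi,k'R]=-J\big((\Xi h'+h'\Xi)R-h'Z\big).
\]
Because $h'\ge0$,
\[
\norm{\Xi h'+h'\Xi}_2^2=2\norm{h'\Xi}_2^2+2\norm{h'^{1/2}\Xi h'^{1/2}}_2^2\ge2\norm{h'\Xi}_2^2 .
\]
Hence $\Psi(k'R)\ge x^2-y^2$. Next,
\[
\Psi(R,h'^2R)=\Et\langle Zh',\Xi h'R\rangle-\Et\langle h'Z,Rh'\Xi\rangle\le2xy .
\]
Since $8xy\le2x^2+8y^2$, we conclude that
\begin{equation}\label{eq:step1}
\avg{\Theta(R_{gE})}\ge\Theta(R)+2x^2-12y^2-C(r\eta+\delta\eta^2).
\end{equation}

\emph{Step 2: the update of $\Xi$.} Averaging over $\tilde\eps$ gives
\[
\Et\norm{[\Xi_+,R]}_2^2=\Et\norm{[D\Xi D,R]}_2^2+r^2,\qquad \Et\norm{\Xi_+}_2^2=\Et\norm{D\Xi D}_2^2+\eta^2 .
\]
The two expectations on the right equal $2\beta(D^2,D^2)-2\beta(DRD,DRD)$ and $\beta(D^2,D^2)$. We have $D=\Id-3h'^2+O_1(r\eta+\eta^4)$. By \eqref{eq:forms}, up to an error $O(r\eta+\eta^4)$, we may replace $D$ with $\Id-3h'^2$ and keep only the terms of degree at most one in $h'^2$. As $h'$ commutes with $R$, the terms of degree one are
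\[
-6\,\Et\langle h'^2Z+Zh'^2,Z\rangle=-12y^2,\qquad -6\,\Et\langle h'^2\Xi+\Xi h'^2,\Xi\rangle=-12x^2 .
\]
Using $r^2\le2r\eta$, we find
\[
\Theta_+(R)=\Theta(R)-12y^2+2x^2-\tfrac16\eta^2+O(r\eta+\eta^4).
\]
Subtracting this from \eqref{eq:step1} proves the lemma.
\end{proof}

\subsection{Proof of Theorem \ref{thm:A}}

For $a\in(0,1]$, Lemmas \ref{lem:gain} and \ref{lem:test} give
\begin{equation}\label{eq:onestep}
\avg{\cV(g,E)+a\Theta(R_{gE})}-a\Theta_+(R)\ge\tfrac18r^2-Car\eta+\big(\tfrac a6-C\delta\big)\eta^2\ge\big(\tfrac a6-2C^2a^2-C\delta\big)\eta^2 .
\end{equation}
Fix $a$ and then $\delta$ so small that the last coefficient is a positive constant $c$.

Let $\Xi_0=0$, and obtain $\Xi_i$ from $\Xi_{i-1}$ by \eqref{eq:Xi} with $s=s_i$. The corresponding functions $\Theta_i$ are deterministic. Put $E_N=E$ and $E_{i-1}=g_iE_i$. The subspace $E_i$ is Lagrangian and depends only on $\eps_{i+1},\dots,\eps_N$. Conditioning on these signs and applying \eqref{eq:onestep}, we get
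\[
\E\,\cV(g_i,E_i)+a\,\E\,\Theta_{i-1}(R_{E_{i-1}})-a\,\E\,\Theta_i(R_{E_i})\ge c\eta_i^2 .
\]
Now sum over $i$, and use $\Theta_0=0$ and $\Theta_N\ge-\frac16\Et\norm{\Xi_N}_2^2\ge-n$. \qed

\section{Extracting shears from a random potential}\label{sec:extract}

\subsection{Statement of the main estimate}

Fix $\tau\in(0,1]$, $\theta\in(0,1)$ and $\Lambda\ge1$. Constants in this section depend only on these three numbers. Let $\varphi$ be a smooth function with values in $[0,1]$, compactly supported in $(0,\tau)$ and equal to $1$ on $[\tau/8,7\tau/8]$. For $l=0,\dots,N-1$ put
\[
I_l=[l\tau,(l+1)\tau],\qquad I_l^\circ=l\tau+[\tau/8,7\tau/8],\qquad\varphi_l(t)=\varphi(t-l\tau).
\]
We call $I_l$ a \emph{block}, and a pair $\alpha=(l,j)$ with $1\le j\le n$ a \emph{cell}.

\begin{assumption}\label{ass}
The random potential $Q$ on $[0,N\tau]$ has the form
\[
Q(t)=Q^*(t)+\sum_{\alpha=(l,j)\in\mathcal C}w_\alpha(t,\xi_\alpha)\,e_je_j^\top .
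\]
The potential $Q^*$, the set of cells $\mathcal C$ and the continuous functions $w_\alpha$ are deterministic. The $\xi_\alpha$ are independent and uniform on $[0,\sigma]$, where $0<\sigma\le\theta$. Finally, $w_\alpha(t,0)=0$ and, with a sign that depends only on $\alpha$,
\[
\theta\varphi_l(t)\le\pm\partial_\xi w_\alpha(t,\xi)\le\theta^{-1}\varphi_l(t).
\]
\end{assumption}

A cell $(l,j)\in\mathcal C$ is \emph{active} if $\sum_i\mm_{ij}(Q^*;I_l)\le\Lambda$. The next proposition selects a random set of active cells, which we call \emph{hidden}. Each hidden cell contributes to volume growth, and the response between the other active cells is limited.

\begin{proposition}\label{prop:main}
There are $c,C,\rho_0>0$ such that the following holds under Assumption \ref{ass}, whenever $\rho_*\ge\rho_0$ and $\sigma\rho_*\le c$. There is a random set of hidden cells, of cardinality $\nu$, such that
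\begin{equation}\label{eq:main1}
\E\log\norm{\wedge^nA_Q(N\tau,0)}\ge c(\sigma\rho_*)^2\,\E\nu-n .
\end{equation}
Moreover, let $m\ge1$. For $0\le l<N-m$, let $\mathcal S_l$ be the set of $j$ for which $(l,j)$ and $(l+m,j)$ are both active and not hidden, and put $\mm=\mm(Q;[l\tau,(l+m+1)\tau])$. Then
\begin{equation}\label{eq:main2}
\sum_{j\in\mathcal S_l}\norm{\Gamma^Q_{jj}}_{L^2(I^\circ_{l+m}\times I^\circ_l)}\le4\rho_*n+\sqrt{3F_l}\,\norm{\mm^2}_2+Cm\sigma\tr\mm^3 ,
\end{equation}
for some random variables $F_l\ge0$ with $\sum_l\E F_l\le Cm(\sigma\rho_*)^2\,\E\nu$.
\end{proposition}

The rest of this section is devoted to the proof. Every potential that appears is obtained from $Q^*$ by adding, for some of the cells, an average of values of $w_\alpha(t,\cdot)$. Such a term is bounded by $\sigma\varphi_l/\theta\le1$. So each of these potentials differs from $Q^*$, and from $Q$, by a diagonal potential of norm at most $\sigma/\theta$. Their propagators are therefore controlled by both $\mm(Q^*;\cdot)$ and $\mm(Q;\cdot)$.

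\subsection{The conditioning procedure}

For a cell $\alpha=(l,j)$ and a potential $Q'$, define an operator $\ba_\alpha[Q']:L^2(I_l)\to\R^{2n}$ by
\[
\ba_\alpha[Q']f=\int_{I_l}\varphi_l(t)^{1/2}f(t)\,A_{Q'}(N\tau,t)b_j\,\dee t .
\]
The binary digits of the numbers $\xi_\alpha/\sigma$ are independent and fair. We reveal all but finitely many of them, working backward in time. Along the way we update a symplectic matrix $P$, a reference potential $\bar Q$ and a set of \emph{pending} cells.

To begin, set $P=\Id$. Reveal $\xi_\alpha$ for the inactive cells of $\mathcal C$, and let $\bar Q$ be $Q^*$ plus their contributions. All active cells are pending. As long as some cell is pending, let $l$ be the latest block containing one. For the pending cells $\alpha$ of that block, compute
\[
\rho_\alpha=\norm{P\ba_\alpha[\bar Q]}_4^2 ,
\]
and perform one of the following two steps.

\begin{itemize}
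\item[(a)] If all $\rho_\alpha\le\rho_*$, reveal $\xi_\alpha$ for all of these cells and add their contributions to $\bar Q$. They are no longer pending.
\item[(b)] Otherwise, take the cell $\alpha=(l,j)$ with the \emph{largest} $\rho_\alpha$, breaking ties by a fixed rule. It is declared hidden and is no longer pending. Choose the digit of $\xi_\alpha$ whose place value $u\in\{\sigma/2,\sigma/4,\dots\}$ satisfies
\[
\sigma\rho_*/4<u\rho_\alpha\le\sigma\rho_*/2 ,
\]
and reveal all the other digits of $\xi_\alpha$. Then $w_\alpha(t,\xi_\alpha)=\bar w(t)+\eps v(t)$. Here $\bar w$ and $v$ are known, the sign $\eps$ encodes the unrevealed digit, and
\[
\tfrac12\theta u\varphi_l\le v\le\tfrac12\theta^{-1}u\varphi_l .
\]
Put
\[
\bar\bc=P\ba_\alpha[\bar Q]\,(v/\varphi_l)^{1/2},\qquad\bar M=\bar\bc\,\bar\bc^\top,\qquad s=\tfrac12(\bar MJ-J\bar M),\qquad k=J|s| ,
\]
where $(v/\varphi_l)^{1/2}$ acts by multiplication. Finally, add $\bar we_je_j^\top$ to $\bar Q$ and replace $P$ with $e^{-ks}P$.
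\end{itemize}
The matrices $s$ and $ks$ are symmetric and anticommute with $J$. In particular $P$ remains symplectic.

Number the steps of type (b) by $i=1,\dots,\nu$. Attach the index $i$ to the objects of the $i$th such step, and let $P_i$ be the value of $P$ after it, with $P_0=\Id$. Let $\mathscr F$ be generated by everything that is revealed. The procedure never consults a hidden digit. Hence the event that it hides a prescribed list of digits is determined by the remaining digits. It follows that, given $\mathscr F$, the quantities $\nu,s_i,v_i,P_i$ are known and $\eps_1,\dots,\eps_\nu$ are independent fair signs.

Define
\[
Q_i=Q-\sum_{i'\le i}\eps_{i'}v_{i'}e_{j_{i'}}e_{j_{i'}}^\top,\qquad g_i=P_{i-1}A_{Q_{i-1}}(N\tau,0)A_{Q_i}(N\tau,0)^{-1}P_i^{-1}.
\]
Given $\mathscr F$, the potential $Q_i$ depends only on $\eps_{i+1},\dots,\eps_\nu$, and $g_i$ depends only on $\eps_i,\dots,\eps_\nu$.

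Different cells of one block act at the same time, and their effects do not commute. The next lemma controls this. It is the reason for choosing the largest $\rho_\alpha$ in step (b).

\begin{lemma}\label{lem:transfer}
Consider the start of any step, with current block $l$. Suppose that $Q'-\bar Q$ is a sum over the pending cells $\beta=(l',j')$ of terms $\tilde w_\beta e_{j'}e_{j'}^\top$ with $|\tilde w_\beta|\le\sigma\varphi_{l'}/\theta$. Then for every pending cell $\alpha=(l,j)$,
\[
\norm{P\ba_\alpha[Q']-P\ba_\alpha[\bar Q]}_4\le\frac{\sigma\Lambda}\theta\max_\beta\rho_\beta^{1/2},
\]
where the maximum is over the pending cells of block $l$.
\end{lemma}

\begin{proof}
The two potentials agree after block $l$. By Duhamel's formula,
\[
\ba_\alpha[Q']-\ba_\alpha[\bar Q]=\sum_{\beta=(l,j')}\ba_\beta[\bar Q]\,K_\beta ,
\]
where $K_\beta$ is the operator on $L^2(I_l)$ with kernel $-\mathbf 1_{t'>t}\,\tilde w_\beta(t')\varphi_l(t')^{-1/2}\,\Gamma^{Q'}_{j'j}(t',t)\,\varphi_l(t)^{1/2}$. Thus $\norm{K_\beta}\le\sigma\theta^{-1}\mm_{j'j}(Q^*;I_l)$. Sum over $j'$ and use that $\alpha$ is active.
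\end{proof}

\subsection{Each hidden cell produces a shear}

\begin{lemma}\label{lem:isshear}
If $\rho_0$ is large and $\sigma\rho_*$ is small enough, then $g_i$ satisfies \eqref{eq:shear}, and
\[
C^{-1}\sigma\rho_*\le\norm{s_i}_2\le C\sigma\rho_*\le\delta .
\]
\end{lemma}

\begin{proof}
Let $P$ and $\bar Q$ have their values at the start of the step. Drop the index $i$ from $\eps,v,s,k$, and write $\rho=\rho_\alpha>\rho_*$. The bounds on $v$ show that $\norm{\bar M}_2=\norm{\bar\bc}_4^2$ is comparable to $u\rho$, and hence to $\sigma\rho_*$. Put
\[
\bc=P\ba_\alpha[Q_i]\,(v/\varphi_l)^{1/2},\qquad M=\bc\bc^\top .
\]
Lemma \ref{lem:transfer} applies to $Q'=Q_i$, and $\rho$ is the maximum there. So $\norm{\bc-\bar\bc}_4\le C\sigma\norm{\bar\bc}_4$, and
\begin{equation}\label{eq:MM}
\norm{M-\bar M}_2\le C\sigma\norm{\bar M}_2 .
\end{equation}
The operator $\bc^\top J\bc$ has kernel $-(v(t')v(t))^{1/2}\,\Gamma^{Q_i}_{jj}(t',t)$, and similarly for $\bar\bc$. Since $\alpha$ is active,
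\begin{equation}\label{eq:iso}
\norm{\bc^\top J\bc}_2+\norm{\bar\bc^\top J\bar\bc}_2\le Cu\le C\rho^{-1}\norm{\bar M}_2 .
\end{equation}

We first show that $\bar MJ$ is close to $k+s$. Let $\tilde M=J^\top\bar MJ$ and $h_1=\frac12(\bar M+\tilde M)\ge0$. Then $\bar MJ=s+Jh_1$ and $s^2=\frac14(\bar M-\tilde M)^2$. By \eqref{eq:PS} and \eqref{eq:iso},
\[
\norm{h_1-|s|}_2^2\le\tfrac12\norm{\bar M\tilde M+\tilde M\bar M}_1\le\norm{\bar\bc\,(\bar\bc^\top J\bar\bc)\,\bar\bc^\top}_1\le C\rho^{-1}\norm{\bar M}_2^2 .
\]
Also $\frac12\norm{\bar M}_2\le\norm{h_1}_2\le\norm{\bar M}_2$. So for large $\rho_0$, the number $\eta=\norm s_2$ is comparable to $\norm{\bar M}_2$. Together with \eqref{eq:MM}, this gives
\begin{equation}\label{eq:MJ}
MJ=k+s+O_2\big((\sigma+\rho^{-1/2})\eta\big).
\end{equation}

Next we expand $g_i$. Let $a(t)=PA_{Q_i}(N\tau,t)b_j$ and
\[
Y(t)=PA_{Q_i}(N\tau,t)A_{Q_{i-1}}(t,0)A_{Q_i}(0,N\tau)P^{-1}.
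\]
Then $Y(0)=\Id$, $\dot Y=\eps v\,aa^\top JY$ and $g_i=Y(N\tau)e^{ks}$. Iterating the integral equation for $Y$ yields
\[
Y(N\tau)=\Id+\sum_{r\ge1}\eps^r\,\bc\,K^{r-1}\bc^\top J ,
\]
where $K$ is obtained by restricting the kernel of $\bc^\top J\bc$ to $t'>t$. By \eqref{eq:iso}, $\norm K_2\le C\eta/\rho$. For $r\ge2$ we have $\norm{\bc K^{r-1}\bc^\top}_1\le\norm\bc_4^2\norm K_2^{r-1}$. Therefore
\[
g_i=\Id+\eps MJ+ks+O_1(\rho^{-1}\eta^2+\eta^3).
\]
The matrix $M$ does not depend on $\eps$. In view of \eqref{eq:MJ}, both bounds in \eqref{eq:shear} hold once $\sigma$, $\eta$ and $\rho^{-1}$ are small enough.
\end{proof}

\begin{proof}[Proof of \eqref{eq:main1}]
We have $A_Q(N\tau,0)=g_1\cdots g_\nu\bar A$, where $\bar A=P_\nu A_{Q_\nu}(N\tau,0)$ is symplectic and $\mathscr F$-measurable. Since $\det\bar A=1$, one of the subspaces $\R^n\times\{0\}$ and $\{0\}\times\R^n$ has its volume expanded by $\bar A$ by a factor of at least one. Call it $E$. Then
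\[
\log\norm{\wedge^nA_Q(N\tau,0)}\ge\cV(g_1\cdots g_\nu,\bar AE).
\]
Apply Theorem \ref{thm:A} conditionally on $\mathscr F$, using Lemma \ref{lem:isshear}.
\end{proof}

\subsection{The response between cells that are not hidden}

\begin{proof}[Proof of \eqref{eq:main2}]
Let $i$ and $i'$ be the numbers of hidden cells in the blocks with index at least $l$ and at least $l+m$, respectively. Put
\[
G=g_{i'+1}\cdots g_i,\qquad F_l=\log\det\tfrac12(\Id+G^\top G).
\]

\emph{Step 1: $G$ has few large singular values.} Since $G$ is symplectic, $F_l$ is the sum of $2\log\cosh\log x$ over its $n$ largest singular values $x$. So $F_l\ge0$, and at most $3F_l$ singular values exceed $2$.

On the other hand, $F_l=2\cV(\Id\oplus G,E)$, where $E$ is the diagonal in $\R^{2n}\oplus\R^{2n}$. Apply the factors of $G$ one at a time, starting with $g_i$, and use Lemma \ref{lem:compare} with $\hat g=\Id$. By Lemma \ref{lem:isshear}, each factor adds at most $C(\sigma\rho_*)^2$ in conditional expectation. Thus $\E[F_l\mid\mathscr F]\le C(\sigma\rho_*)^2(i-i')$. The sum of $i-i'$ over $l$ is at most $m\nu$, which gives the stated bound on $\sum_l\E F_l$.

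\emph{Step 2: the response as a matrix element of $G$.} For $j\in\mathcal S_l$, put
\[
X_j=P_i\,\ba_{(l,j)}[Q_i],\qquad X_j'=P_{i'}\,\ba_{(l+m,j)}[Q_{i'}].
\]
Both cells were removed in steps of type (a), at which the values of $P$ were $P_i$ and $P_{i'}$. By Lemma \ref{lem:transfer}, both $\norm{X_j}_4^2$ and $\norm{X_j'}_4^2$ are at most $2\rho_*$.

Since $Q_i=Q_{i'}$ on $[0,l\tau]$, we have $G=P_{i'}A_{Q_{i'}}(N\tau,l\tau)A_{Q_i}(l\tau,N\tau)P_i^{-1}$. Hence the operator $T_{j'j}=X_{j'}'^{\top}JGX_j$ has kernel
\[
\varphi_{l+m}(t')^{1/2}\,\varphi_l(t)^{1/2}\ b_{j'}^\top JA_{Q_{i'}}(t',l\tau)A_{Q_i}(l\tau,t)b_j .
\]
In particular $\norm{T_{j'j}}_2\le(\mm^2)_{j'j}$. If $Q_i$ and $Q_{i'}$ are replaced by $Q$, this kernel becomes $-\Gamma^Q_{j'j}$ on $I^\circ_{l+m}\times I^\circ_l$. Duhamel's formula bounds the effect of this replacement, and gives
\begin{equation}\label{eq:hybrid}
\norm{\Gamma^Q_{jj}}_{L^2(I^\circ_{l+m}\times I^\circ_l)}\le\norm{T_{jj}}_2+Cm\sigma(\mm^3)_{jj}.
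\end{equation}

\emph{Step 3: a trace estimate.} The singular value decomposition of $T_{jj}$, which has rank at most $2n$, provides operators $O_j,O_j'$ defined on $\R^{2n}$ such that
\[
\norm{O_j}_4,\ \norm{O_j'}_4\le1,\qquad\tr(O_j'^\top T_{jj}O_j)=\norm{T_{jj}}_2 .
\]
Form the block rows $X=(X_jO_j)_{j\in\mathcal S_l}$ and $X'=(X_j'O_j')_{j\in\mathcal S_l}$, and put $\mathbf T=X'^\top JGX$. Then
\[
\norm X_2^2,\ \norm{X'}_2^2\le2\rho_*n,\qquad\norm{\mathbf T}_2\le\norm{\mm^2}_2,\qquad\tr\mathbf T=\sum_{j\in\mathcal S_l}\norm{T_{jj}}_2 .
\]
Let $\Pi$ be the orthogonal projection onto the vectors $z$ such that $Xz$ is orthogonal to all right singular vectors of $G$ with singular value above $2$. By Step 1, $\Id-\Pi$ has rank at most $3F_l$. Also $\norm{GX\Pi}_2\le2\norm X_2$. Therefore
\[
\tr\mathbf T=\tr\mathbf T\Pi+\tr\mathbf T(\Id-\Pi)\le4\rho_*n+\sqrt{3F_l}\,\norm{\mm^2}_2 .
\]
Together with \eqref{eq:hybrid}, this proves \eqref{eq:main2} and completes the proof of Proposition \ref{prop:main}.
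\end{proof}

\section{From Poisson brackets to Lyapunov exponents}\label{sec:B}

In this section we prove Theorem \ref{thm:B}. Throughout, $(q,p)$ is the stationary solution of \eqref{eq:SDE} with $\gamma\le1$, and $Q$ is given by \eqref{eq:Q}.

\subsection{Independent variables inside the Langevin path}

The noise in \eqref{eq:SDE} does not appear in the linearized equation, and changing it at one time alters the whole future. For this reason we perturb the path $q$ rather than the noise.

\begin{lemma}\label{lem:flat}
Let $\mathcal J$ be a set of vertices at mutual distance at least $3$, and let $\sigma>0$. On an extension of the probability space there is a $\sigma$-field $\mathscr F_0$, together with an $\mathscr F_0$-measurable path $q^*$ and an $\mathscr F_0$-measurable set of \emph{flat} cells in $\{0,\dots,N-1\}\times\mathcal J$, such that on $[0,N\tau]$
\[
q=q^*+\sum_{\alpha=(l,j)\text{ flat}}\xi_\alpha\varphi_l\,e_j .
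\]
Given $\mathscr F_0$, the $\xi_\alpha$ are independent and uniform on $[0,\sigma]$. Each cell $(l,j)$ with $j\in\mathcal J$ fails to be flat with probability at most $C_\tau\sigma/\sqrt\gamma$.
\end{lemma}

\begin{proof}
For $\alpha=(l,j)$ with $j\in\mathcal J$, put $x_\alpha=\int\varphi_l''\,\dee p_j\big/\int(\varphi'')^2\,\dee t$, and let $\hat q=q-\sum_\alpha x_\alpha\varphi_le_j$. Consider the reference law under which the initial point has law $\mu$, $\dee q=p\,\dee t$, and $p-p(0)$ is $\sqrt{2\gamma}$ times an independent Wiener process. Under this law the $x_\alpha$ are independent Gaussians, and they are independent of $\hat q$.

Neither process explodes. By Girsanov's theorem, the true law therefore has density
\[
\exp\sum_{i=1}^n\sum_{l=0}^{N-1}\Big(\frac1{2\gamma}\int_{I_l}Y_i\,\dee p_i-\frac1{4\gamma}\int_{I_l}Y_i^2\,\dee t\Big),\qquad Y=-\nabla U(q)-\gamma p .
\]
The stochastic integrals can be evaluated pathwise by integration by parts. The term indexed by $(i,l)$ involves only the vertex $i$ and its neighbors during $I_l$, so it depends on at most one $x_\alpha$. Thus, under the true law, the $x_\alpha$ are independent given $\hat q$, with smooth positive densities $f_\alpha$.

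Differentiating the Gaussian factor and the density above, and using $\dee p-Y\,\dee t=\sqrt{2\gamma}\,\dee W$, we obtain
\[
(\log f_\alpha)'(x_\alpha)=-\frac1{\sqrt{2\gamma}}\int_{I_l}\big(\varphi_l''e_j+\gamma\varphi_l'e_j+\varphi_l\nabla^2U(q)e_j\big)\cdot\dee W .
\]
By the It\^o isometry and Lemma \ref{lem:gibbs}, $\E\int|f_\alpha'|\,\dee x=\E|(\log f_\alpha)'(x_\alpha)|\le C_\tau/\sqrt\gamma$.

Partition $\R$ into intervals of length $\sigma$, and let $K_\alpha$ be the one containing $x_\alpha$. Using independent extra randomness, declare $\alpha$ flat with probability $\inf_{K_\alpha}f_\alpha/f_\alpha(x_\alpha)$. Given $\hat q$, this fails with probability at most $\sigma\int|f_\alpha'|\,\dee x$. Let $\mathscr F_0$ be generated by $\hat q$, the intervals $K_\alpha$, the set of flat cells, and the values $x_\alpha$ of the other cells. Given $\mathscr F_0$, the $x_\alpha$ of the flat cells are independent and uniform on $K_\alpha$. Take $\xi_\alpha=x_\alpha-\inf K_\alpha$.
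\end{proof}

\subsection{Proof of Theorem \ref{thm:B}}

Put $\zeta_1=\zeta/(14(\Delta^2+1))$. We will choose $\tau,\theta,\Lambda$ and $c_1$ depending only on $\mathcal K,\Delta,\zeta$, and take $\sigma=c_1\sqrt\gamma$. Below, ``for small $\gamma$'' refers to a threshold that may also depend on $B$ and $t_0$, but not on the graph.

\emph{Step 1: most cells are active.} Let $\mathcal J$ be any set as in Lemma \ref{lem:flat}. Let $\mathcal C$ be the set of flat cells $(l,j)$ such that
\begin{equation}\label{eq:good}
\theta\le|V'''(q_j^*(t)+x)|\le\theta^{-1}\qquad\text{for all }t\in I_l,\ x\in[0,\sigma].
\end{equation}
Condition on $\mathscr F_0$ and also on the $\xi_\alpha$ of the flat cells outside $\mathcal C$, and absorb the latter into $q^*$. For small $\gamma$, Assumption \ref{ass} then holds conditionally, with
\[
Q^*=\nabla^2U(q^*)-\tfrac14\gamma^2\Id,\qquad w_\alpha(t,\xi)=V''\big(q_j^*(t)+\xi\varphi_l(t)\big)-V''\big(q_j^*(t)\big).
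\]

We estimate the probability that \eqref{eq:good} fails. Since $\E\int_{I_l}|p_j|\,\dee t\le\tau$, with probability at least $1-\sqrt\tau$ all the points in \eqref{eq:good} lie within $\sqrt\tau+\sigma\le2\sqrt\tau$ of $q_j(l\tau)$. By Lemma \ref{lem:gibbs}, with probability at least $1-C\sqrt\tau$ we have $|q_j(l\tau)|\le\tau^{-1/2}$, and $q_j(l\tau)$ is at distance at least $3\sqrt\tau$ from the real part of every root of $V'''$. On these two events \eqref{eq:good} holds, for a suitable $\theta=\theta(\tau,\mathcal K)$.

Since $\norm{Q^*-Q}\le1$, Lemma \ref{lem:loc} applies to $Q^*$. Altogether, a cell $(l,j)$ with $j\in\mathcal J$ fails to be active with probability at most $C\sqrt\tau+C_\tau c_1+C/\Lambda$. Fix $\tau$, and then $\theta$, $c_1$ and $\Lambda$, so that this is at most $\zeta_1/8$.

\emph{Step 2: choice of the lag and of $\mathcal J$.} Let $\pi(t)=n^{-1}\sum_j\PP(|\Gamma^Q_{jj}(t,0)|\ge B/2)$. By \eqref{eq:hyp} and Lemma \ref{lem:small}, $\int_{t_0}^{t_0+1}\pi\,\dee t\ge\zeta/2$ for small $\gamma$. The interval $[t_0,t_0+1]$ is covered by at most $3/\tau$ intervals $[m\tau-\tau/2,m\tau+\tau/2]$, with $1\le m\le(t_0+2)/\tau$. Fix an $m$ for which the integral of $\pi$ over this interval is at least $\zeta\tau/6$.

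Let $y_{l,j}\in[0,1]$ be the proportion of the pairs $(t',t)\in I^\circ_{l+m}\times I^\circ_l$ at which $|\Gamma^Q_{jj}(t',t)|\ge B/2$. For a uniformly chosen pair, the density of $t'-t$ is at least $4/(9\tau)$ on the interval just selected. By stationarity, $\E y_{l,j}$ does not depend on $l$, and $\sum_j\E y_{l,j}\ge\zeta n/14$.

By greedy coloring, the vertices split into $\Delta^2+1$ sets, each consisting of vertices at mutual distance at least $3$. Let $\mathcal J$ be one of them with
\begin{equation}\label{eq:y}
\sum_{j\in\mathcal J}\E y_{l,j}\ge\zeta_1n .
\end{equation}

\emph{Step 3: conclusion.} Put $\rho_*=\zeta_1\tau B/48$, and take $B_0$ so large that $\rho_*\ge\rho_0$. For small $\gamma$ we may apply Proposition \ref{prop:main} conditionally. Taking expectations in \eqref{eq:main1} and using \eqref{eq:L}, we get
\begin{equation}\label{eq:nu}
\limsup_{N\to\infty}\frac{\E\nu}N\le\frac{CL}{(\sigma\rho_*)^2},\qquad\limsup_{N\to\infty}\frac1N\sum_l\E F_l\le CmL .
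\end{equation}
The norm on the left of \eqref{eq:main2} is at least $\frac38\tau B\sqrt{y_{l,j}}\ge\frac13\tau By_{l,j}$. Hence
\[
\sum_{j\in\mathcal J}y_{l,j}\le\#(\mathcal J\setminus\mathcal S_l)+\frac3{\tau B}\Big(4\rho_*n+\sqrt{3F_l}\,\norm{\mm^2}_2+Cm\sigma\tr\mm^3\Big).
\]
Each $j\in\mathcal J\setminus\mathcal S_l$ has a cell in block $l$ or $l+m$ that is either not active or hidden. Take expectations, average over $l$, and let $N\to\infty$. Using \eqref{eq:y}, Step 1, \eqref{eq:nu}, Lemma \ref{lem:loc} and the Cauchy--Schwarz inequality, we arrive at
\[
\zeta_1\le\frac{\zeta_1}4+\frac{C_1L}{n(\sigma\rho_*)^2}+\frac{\zeta_1}4+C_2\Big(\sqrt{L/n}+\sigma\Big).
\]
Here $C_1$ depends only on $\mathcal K,\Delta,\zeta$, while $C_2$ may also depend on $t_0$.

Suppose that $L/n\le\zeta_1(\sigma\rho_*)^2/(4C_1)$. Then the second term is at most $\zeta_1/4$, and the last term is $O(\sqrt\gamma)$ uniformly in the graph. For small $\gamma$ this is a contradiction. Therefore $L\ge2cB^2\gamma n$, with $c>0$ depending only on $\mathcal K,\Delta,\zeta$. After increasing $B_0$ so that $cB_0^2\ge1/2$, the theorem follows from \eqref{eq:L}. \qed

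\section{Shear in the Hamiltonian flow}\label{sec:shear}

It remains to verify \eqref{eq:hyp} for arbitrarily large $B$, with $\zeta$ independent of $B$.

\subsection{Shear between invariant tori: proof of Theorem \ref{thm:C}(i)}

We use the following classical form of the KAM theorem.

\begin{theorem}[\cite{Kol,Pos}]\label{thm:KAM}
Let $H_0(I)$ be real analytic, with positive definite Hessian, near a closed ball in $\R^n$. Let $H(I,\vartheta)$ be real analytic and close enough to $H_0$ on a fixed complex neighborhood of the product of this ball with $\mathbb T^n$. Then a set of positive Lebesgue measure is filled by invariant tori of $H$. Near each torus there are smooth symplectic coordinates $(I,\vartheta)$ in which the torus is $\{I=0\}$ and
\[
H=\mathrm{const}+\omega\cdot I+\tfrac12I\cdot\Omega(\vartheta)I+O(|I|^3).
\]
The vector $\omega$ has rationally independent components, and $\Omega(\vartheta)$ is positive definite.
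\end{theorem}

Let $v_0$ be the leading coefficient of $V$. Multiply positions by $a^{-1}$, momenta by $a^{-d}$ and time by $a^{d-1}$. The Hamiltonian becomes $\sum_j(\frac12p_j^2+v_0q_j^{2d})+O(a^{-1})$ on bounded complex sets. Where all the actions are positive, the main term equals a positive constant times $\sum_jI_j^{2d/(d+1)}$, and its Hessian is positive definite. Theorem \ref{thm:KAM} therefore applies for large $a$. Undoing the scaling, we obtain a union of tori which has positive $\mu$-measure.

Consider a point $\vartheta_0$ on one of these tori at which $p_1\ne0$. Put $X(\vartheta)=\partial_\vartheta q_1(0,\vartheta)$. Since $\omega\cdot X=p_1$, we have $X(\vartheta_0)\ne0$. In the linearized flow $\delta I$ is constant, and
\[
\delta\vartheta(t)=t\bar\Omega\,\delta I+o(t),
\]
where $\bar\Omega$ is the mean of $\Omega$. The initial variation $\partial/\partial p_1$ is, up to sign, the Hamiltonian vector field of $q_1$, so it has $\delta I=\pm X(\vartheta_0)$. Thus
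\[
\chi_1(t)=\pm t\,X(\vartheta_0+\omega t)\cdot\bar\Omega X(\vartheta_0)+o(t).
\]
The continuous function $\vartheta\mapsto X(\vartheta)\cdot\bar\Omega X(\vartheta_0)$ is positive at $\vartheta_0$. By equidistribution, $|\chi_1(t)|\to\infty$ along a set of times of positive lower density.

By Fatou's lemma there is $\zeta\in(0,1)$, independent of $B$, such that for every $B$
\[
\liminf_{S\to\infty}\frac1S\int_0^S\mu(|\chi_1(t)|\ge B)\,\dee t\ge2n\zeta .
\]
So for every $B$, condition \eqref{eq:hyp} holds with some $t_0\ge1$. Theorem \ref{thm:B} gives $\liminf_{\gamma\to0}(\lambda_1+\dots+\lambda_n)/\gamma\ge cB^2n$ for all $B\ge B_0$. \qed

\subsection{Shear of a single oscillator: proof of Theorem \ref{thm:C}(ii)}

Consider the oscillator with Hamiltonian $\frac12p^2+V_0(q)$. Denote its orbits by $(\hat q(t),\hat p(t))$, and put $\hat\chi(t)=\partial\hat q(t)/\partial\hat p(0)$. At energies $\mathcal E$ above all critical values, the orbits have a smooth period $\mathcal T(\mathcal E)$. This period tends to $0$ as $\mathcal E\to\infty$, so $\mathcal T'\ne0$ on some compact interval of such energies.

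The time $t$ map is unchanged if an integer multiple of $\mathcal T(\mathcal E)$ is subtracted from $t$. Differentiating this identity in $\hat p(0)$ gives, uniformly over that interval,
\[
\hat\chi(t)=-\frac{\mathcal T'(\mathcal E)}{\mathcal T(\mathcal E)}\,t\,\hat p(0)\hat p(t)+O(1).
\]
Fix a closed disc $\mathcal D$ in this energy range on which $p\ne0$. The zeros of $\hat p(t)$ are simple. By compactness, there is $c'>0$ such that $|\hat p(t)|\ge c'$ on at least half of every time interval of unit length. Hence for each $B$ there is $t_0\ge1$ such that every orbit starting in $\mathcal D$ has $|\hat\chi(t)|\ge2B$ on at least half of $[t_0,t_0+1]$.

Let $\mathcal K$ be a compact neighborhood of $(V_0,0)$ in $\mathcal P$. By Lemma \ref{lem:gibbs}, with probability at least $1/2$ all neighbors $i$ of a given vertex $j$ have $|q_i|\le C$. On that event, the conditional density of $(q_j,p_j)$ given the other coordinates is bounded below on $\mathcal D$. Therefore
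\[
\mu\big((q_j,p_j)\in\mathcal D\big)\ge\zeta_0>0 ,
\]
uniformly over $\mathcal K$, the graph and $j$. Let $c$ and $B_0$ be the constants of Theorem \ref{thm:B} for $\zeta=\zeta_0/4$. Fix $B\ge B_0$ with $cB^2\ge K$, and then fix $t_0$ as above.

Let $\epsilon$ be the distance from $(V,\kappa)$ to $(V_0,0)$. Under the Hamiltonian flow, $(q_j,p_j)$ solves the equation of the single oscillator with the additional force $f=V_0'(q_j)-\partial_jU(q)$. By invariance of $\mu$ and Lemma \ref{lem:gibbs}, $\E\int_0^{t_0+1}|f|\,\dee t\le C\epsilon$. Here and below the constants may depend on $t_0$.

Suppose that $(q_j,p_j)$ starts in $\mathcal D$ and that this integral is at most $\sqrt\epsilon$. By Gr\"onwall's inequality, $q_j$ stays within $C\sqrt\epsilon$ of the orbit $\hat q$ with the same initial point, up to time $t_0+1$. So the scalar potentials $Q_{jj}$ and $V_0''(\hat q)$ are within $C\sqrt\epsilon$ of each other, and so are their propagators. By the last statement of Lemma \ref{lem:loc} and Markov's inequality, for small $\epsilon$ and each $t\le t_0+1$,
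\[
\mu\big((q_j,p_j)\in\mathcal D,\ |\chi_j(t)-\hat\chi(t)|>B\big)\le\zeta_0/4 ,
\]
uniformly in the graph and in $j$. The left side of \eqref{eq:hyp} is therefore at least $\zeta_0/2-\zeta_0/4=\zeta$, and Theorem \ref{thm:B} completes the proof. \qed

\subsection{Proof of Corollary \ref{cor:D}}

Multiply positions by $T^{-1/(2d)}$, momenta by $T^{-1/2}$ and time by $T^{1/2-1/(2d)}$. This turns \eqref{eq:SDE} into the same equation at temperature one, with
\[
\hat V(x)=T^{-1}V(T^{1/(2d)}x),\qquad\hat\kappa=\kappa T^{1/d-1},\qquad\hat\gamma=\gamma T^{1/(2d)-1/2}.
\]
The ratios $\lambda_i/\gamma$ are unchanged. As $T\to\infty$, we have $(\hat V,\hat\kappa)\to(v_0x^{2d},0)$, and $\hat\gamma\to0$ uniformly for $\gamma\le1$. Theorem \ref{thm:C}(ii) gives $\lambda_1+\dots+\lambda_n\ge K\gamma n$, which implies (a).

Let $S(x)$ be the piecewise linear interpolation of the partial sums of the exponents. It is concave, so $S(x)\ge K\gamma x$ for $x\le n$. By \eqref{eq:pair}, $S(2n-x)=S(x)+\gamma x-\gamma n$. This is nonnegative at $x=n/K$, which proves (b).

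Finally, the logarithmic rate at which the linearized flow expands an $r$-dimensional volume is at most $\sqrt r$ times the Hilbert--Schmidt norm of the Jacobian matrix of the drift. By Lemma \ref{lem:gibbs}, this gives $S(r)\le C\sqrt{rn}$. If $r$ is the number of positive exponents, then $S(r)\ge K\gamma n$. Hence $r\ge(\gamma/C)^2n$, which proves (c). \qed

\appendix
\section{Proofs of the uniform estimates}\label{app}

\begin{proof}[Proof of Lemma \ref{lem:gibbs}]
Let $F(x)=\exp(ax^{2d-2})$ and $X=\max_j\E[q_j^{2d}F(q_j)]$, which is finite. Integration by parts gives
\[
\E\big[q_jF(q_j)\,\partial_jU\big]=\E\big[(1+(2d-2)aq_j^{2d-2})F(q_j)\big].
\]
We have $xV'(x)\ge cx^{2d}-C$, and $|q_iq_j|F(q_j)\le q_i^2F(q_i)+q_j^2F(q_j)$. Therefore
\[
cX\le C_a\max_j\E\big[(1+q_j^{2d-2})F(q_j)\big]\le\tfrac c2X+C_a' .
\]
This bounds $X$, and hence $\E F(q_j)$. The density $f$ of $q_j$ satisfies $\sup f\le\int|f'|\le\E|\partial_jU|\le C$.
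\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:loc}]
Let $t\le t'$, and expand $A_{Q+D}(t',t)$ in powers of the off-diagonal part of the generator. The $(i,j)$ block is a sum over the walks from $j$ to $i$ in $\mathcal G$, integrated over their ordered jump times. Suppose that a walk makes $b$ jumps and is at the vertex $j(t'')$ at time $t''$. Extend it constantly to all of $I$. The corresponding integrand has norm at most
\[
\kappa^b\exp\int_I\big(1+|Q_{j(t'')j(t'')}(t'')|\big)\,\dee t'' .
\]
This bound does not depend on $t$, $t'$ or $D$. By Jensen's inequality in the time variable, its $L^r$ norm is at most $C\kappa^b$. The jump times range over a simplex of volume at most $S^b/b!$.

Let $\mathbb A$ be the adjacency matrix of $\mathcal G$. Minkowski's inequality, and the symmetry between $t$ and $t'$, give
\[
\norm{\mm_{ij}}_{L^r}\le C\big(e^{\kappa S\mathbb A}\big)_{ij}.
\]
The column sums of $e^{\kappa S\mathbb A}$ are at most $e^{\kappa S\Delta}$. This proves the first estimate, and the second follows by H\"older's inequality. For the last statement, take $D=0$. The walk without jumps gives the scalar propagator, and the remaining walks contribute at most $C(e^{\kappa S\Delta}-1)$ in $L^1$.
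\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:small}]
Let $(q^0,p^0)$ be the Hamiltonian trajectory, and let $w(t)=\sqrt{2\gamma}\,W(t)-\gamma\int_0^tp\,\dee t'$. The vector $(q-q^0,\,p-p^0-w)$ vanishes at time $0$. It solves the linear equation with forcing $(w,0)$ and potential
\[
\hat Q=\int_0^1\nabla^2U\big(q^0+a(q-q^0)\big)\,\dee a .
\]
Both trajectories are stationary, so Lemma \ref{lem:loc} applies to $\hat Q$ by Lemma \ref{lem:gibbs}. For $t\le S$ we have
\[
|q_j(t)-q_j^0(t)|\le\sum_i\mm_{ji}(\hat Q;[0,S])\int_0^S|w_i|\,\dee t' ,
\]
and each $L^r$ norm of the right side is at most $C\sqrt\gamma$. Put $Q^0=\nabla^2U(q^0)$. By Lemma \ref{lem:gibbs}, the same bound holds for the entries of the diagonal matrix $Q-Q^0$. Duhamel's formula gives
\[
|\Gamma^Q_{jj}(t,0)-\chi_j(t)|\le\sum_i\mm_{ji}(Q;[0,S])\,\mm_{ij}(Q^0;[0,S])\int_0^S|Q_{ii}-Q^0_{ii}|\,\dee t' .
\]
The claim follows from H\"older's inequality and Lemma \ref{lem:loc}.
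\end{proof}

\end{document}
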